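# Hard Lefschetz fails for smooth complete toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth complete toric varieties of every dimension $d\ge 12$ on which no degree-two class satisfies the hard Lefschetz theorem. In every odd dimension $d\ge19$, even the weak Lefschetz property can fail. The same statements follow for the basic cohomology of complex moment-angle manifolds. We also construct, in every dimension $d\ge4$, a smooth complete toric variety that is not homotopy equivalent to any compact Kähler manifold.

## 1. Introduction

Let $\Sigma$ be a simplicial fan in $\mathbb R^d$ with ray generators $p_v$, $v\in V$. Put
$$A(\Sigma)=\mathbb R[t_v:v\in V]/(I_\Sigma+J),\qquad \deg t_v=1,$$
where $I_\Sigma$ is the Stanley–Reisner ideal and $J$ is generated by the forms $\sum_v m(p_v)t_v$ with $m\in(\mathbb R^d)^*$.

If $\Sigma$ is complete and rational, then $A^k(\Sigma)=H^{2k}(X_\Sigma;\mathbb R)$ for the toric variety $X_\Sigma$, by the Danilov–Jurkiewicz theorem [CLS, §12.4]. For every complete $\Sigma$, Ishida, Krutowski and Panov [IKP] identified $A(\Sigma)$ with the basic cohomology ring of the canonical foliation on an associated complex moment-angle manifold.

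For complete $\Sigma$, call $\ell\in A^1(\Sigma)$ a *Lefschetz class* if $\ell^{d-2k}:A^k(\Sigma)\to A^{d-k}(\Sigma)$ is an isomorphism for all $k<d/2$. This paper answers the following question.

> Does every complete simplicial fan have a Lefschetz class?

### Previous results

For polytopal fans the answer is yes, by Stanley [St] and McMullen [McM]. Battaglia and Zaffran [BZ] recovered this case from El Kacimi's theorem on transversely Kähler foliations. Braden [Br, §2.2] noted that Lefschetz classes form a Zariski open set, and suggested that they might exist under weaker assumptions than convexity.

The strongest positive result is due to Adiprasito [A1]: every complete simplicial fan has a Lefschetz class *after its rays are perturbed generically*. See also Papadakis–Petrotou [PP] and Karu–Xiao [KX]. The perturbation preserves the Betti numbers, which suffices for the $g$-conjecture. But it changes the variety and its cohomology ring, so it leaves the question open.

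The known negative results concern other rings. They include Artinian reductions of spheres that do not come from fans [A1, A2], algebras of multi-fans [AM], and subalgebras generated by divisors on projective varieties [HW].

Non-projective smooth complete toric varieties are not Kähler. However, they are simply connected and formal [BMM], and their even Betti numbers are unimodal [A1]. To my knowledge, none was known to differ in homotopy type from all compact Kähler manifolds.

### New results

Dimensions of varieties are complex, and cohomology has real coefficients.

**Theorem A.**

1. *For every $r$ there is a smooth complete toric variety $X$ of dimension $12$ such that, for every $\gamma\in H^{16}(X)$, the kernel of $\gamma:H^4(X)\to H^{20}(X)$ has dimension at least $r$.*
2. *Let $2\le k<d/2$ and $d-k\ge10$. There is a smooth complete toric variety $X$ of dimension $d$ such that $\ell^{d-2k}:H^{2k}(X)\to H^{2d-2k}(X)$ is not injective for any $\ell\in H^2(X)$.*

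Taking $k=2$ answers the question negatively in every dimension $d\ge12$. Thus the perturbation in Adiprasito's theorem cannot be removed, even for smooth fans. Taking $d=2k+1\ge19$ shows that the weak Lefschetz property also fails.

**Theorem B.** *For every $d\ge4$ there is a smooth complete toric variety of dimension $d$ whose real cohomology ring is not isomorphic to that of any compact Kähler manifold. In particular, it is not homotopy equivalent to any smooth projective variety.*

Every complete simplicial fan comes from a complex moment-angle manifold [IKP, Construction 4.1]. So Theorem A and [IKP, Theorem 3.4] give the following.

**Corollary C.** *For every $d\ge12$ there is a complex moment-angle manifold, hence an LVMB manifold, whose canonical foliation has complex codimension $d$ and whose basic cohomology contains no Lefschetz class.*

Non-projectivity alone does not cause this failure. Section 6 shows that a Lefschetz class exists whenever all invariant prime divisors are projective.

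### Method

For Theorem A we first build an incomplete smooth fan $\Gamma$ in $(\mathbb R^2)^6$ with 17 rays. It carries a nonzero class of degree 10 that involves all six factors, while any two of its rays together involve at most five factors. We then apply $N$ different shears in each factor. The resulting $N^6$ copies of $\Gamma$ fit together into a fan $\Delta$ with
$$\dim A^{10}(\Delta)\ge N^6,\qquad \dim A^2(\Delta)=O(N^5).$$
For large $N$, no completion of $\Delta$ can have a Lefschetz class.

The fan $\Gamma$ is a higher-dimensional relative of Schönhardt's infinitesimally flexible octahedron, and its class comes from a Cayley–Bacharach relation. Theorem B uses a separate construction, together with Voisin's idea [V] that the ring structure can constrain the Hodge structure.

## 2. Preliminaries

A *face* of a simplicial fan $\Delta$ is a subset of $V$ that spans a cone of $\Delta$. Two distinct rays are *adjacent* if they form a face. Let
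$$D(\Delta)=\Big\{g\in\mathbb R^V:\ \sum_v g(v)p_v=0\Big\}$$
be the space of linear dependencies. The linear forms in $J$ are exactly those vanishing on $D(\Delta)$. So $A(\Delta)$ is the ring of polynomials on $D(\Delta)$, modulo the monomials whose support is not a face. In particular, $A^1(\Delta)=D(\Delta)^*$.

We use four standard facts.

**(F1)** If $\Delta$ is a subfan of $\Sigma$, there is a surjective ring homomorphism $A(\Sigma)\to A(\Delta)$. It sends $t_v$ to $t_v$ if $v$ is a ray of $\Delta$, and to $0$ otherwise.

**(F2)** A simplicial complex on $V$ with vectors $p_v$ defines a simplicial fan provided there is no nonzero dependency $g$ for which both $\{g>0\}$ and $\{g<0\}$ are faces. Indeed, this condition implies that a vector has at most one expression as a nonnegative combination supported on a face.

**(F3)** Every smooth fan is a subfan of a smooth complete fan. To see this, complete it by Sumihiro's theorem [Su], then resolve without changing any smooth cone [CLS, Theorem 11.1.9].

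**(F4)** If $\Sigma$ is smooth and complete, then $A(\Sigma)$ satisfies Poincaré duality with respect to $\int:A^d(\Sigma)\to\mathbb R$. For $\rho\in A^k(\Sigma)$ and a $k$-codimensional cone $\sigma$, put $\rho(\sigma)=\int\rho\prod_{v\in\sigma}t_v$. When the lattice is $\mathbb Z^4$ and $\rho,\rho'\in A^2(\Sigma)$, the fan displacement rule [FS] states that for a generic vector $\xi$,
$$\int\rho\rho'=\sum_{\xi\in\sigma-\tau}|\det(\sigma,\tau)|\,\rho(\sigma)\rho'(\tau).$$
Here $\sigma,\tau$ run over two-dimensional cones, and $\det(\sigma,\tau)$ is the determinant of their four primitive generators.

## 3. A fan with 17 rays

Take 17 vertices
$$x_1,\dots,x_5,\qquad y_1,\dots,y_5,\qquad z_0,\dots,z_6,$$
and use the same letters for the coordinates of $\mathbb R^{17}$. Subscripts of $x$, $y$ and, below, $u$ are read modulo 5. Define
$$h_0=x_1+\dots+x_5,\qquad h_j=x_j+y_j+2y_{j+1}+2y_{j+3}\quad(1\le j\le5),$$
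and put $\beta_0=5$ and $\beta_1=\dots=\beta_5=1$. Let $P=(P_0,\dots,P_5):\mathbb R^{17}\to(\mathbb R^2)^6$ be given by
$$P_j=(h_j+\beta_jz_j,\ h_j+\beta_jz_{j+1}).$$
Let $p_v$ be the image of the basis vector indexed by $v$. All the $p_v$ lie in the nonnegative orthant. Put $\Lambda=P(\mathbb Z^{17})\subset\mathbb Z^{12}$.

Call $j\in\{0,\dots,5\}$ a *colour* of $v$ if the $j$-th block of $p_v$ is nonzero. The colours are as follows.

- The vertex $x_i$ has colours $0$ and $i$.
- The vertex $y_i$ has three colours, none equal to $0$.
- The vertex $z_a$ has colours $\{a-1,a\}\cap\{0,\dots,5\}$.

Consequently,
$$\text{any two vertices together have at most five colours.}\tag{1}$$

**Lemma 1.** *The space $D=\ker P$ is parametrized by*
$$x_i=u_i-u_{i+1}+w,\qquad y_i=u_i+u_{i+1},\qquad z_a=-w,\tag{2}$$
*where $w\in\mathbb R$, $u\in\mathbb R^5$ and $\sum u_i=0$. In particular, $\dim D=5$ and $\Lambda$ has rank 12.*

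*Proof.* Substituting (2) gives $h_0=5w$, and $h_j=w+2\sum u_i=w$ for $j\ge1$. So these vectors lie in $D$.

Conversely, on $D$ all the $z_a$ have a common value $-w$, and $h_j=\beta_jw$. The identity $h_1+\dots+h_5=h_0+5\sum y_i$ gives $\sum y_i=0$. Since 5 is odd, the equations $y_i=u_i+u_{i+1}$ have a unique solution $u$, and it satisfies $\sum u_i=0$. The equation $h_i=w$ now gives the formula for $x_i$. ∎

For arbitrary $u\in\mathbb R^5$ and $w\in\mathbb R$, the expressions (2) satisfy
$$\sum_{i=1}^5x_iy_i=2w\sum_{i=1}^5u_i.\tag{3}$$
In particular, $\sum x_iy_i=0$ on $D$.

Let $Z=\{z_0,\dots,z_6\}$. For each of the 16 subsets $S\subset\{1,\dots,5\}$ of even size, put
$$T_S=\{y_i:i\in S\}\cup\{x_i:i\notin S\}.$$
Let $\Gamma$ be the simplicial complex whose maximal faces are the sets $T_S\cup(Z\setminus\{z_a\})$.

**Lemma 2.** *With the generators $p_v$, the complex $\Gamma$ is a fan. It is smooth with respect to $\Lambda$.*

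*Proof.* Suppose that the positive and negative supports of $g\in D$ are both faces. No face contains $Z$, so $w=0$. No face contains both $x_i$ and $y_i$, so
$$u_i^2-u_{i+1}^2=x_iy_i\le0\quad\text{for all }i.$$
Going around the cycle shows that all $|u_i|$ are equal. Five real numbers of equal absolute value can sum to zero only if they all vanish. Hence $g=0$, and (F2) applies.

For smoothness, let $F=T_S\cup(Z\setminus\{z_a\})$. Suppose that $\lambda\in\mathbb R^{17}$ is supported on $F$ and that $P(\lambda)=P(n)$ with $n\in\mathbb Z^{17}$. We must show that $\lambda$ is integral.

The vector $g=\lambda-n\in D$ has integer coordinates outside $F$. Thus $w\in\mathbb Z$ and, modulo $\mathbb Z$,
$$u_{i+1}\equiv u_i\quad(i\in S),\qquad u_{i+1}\equiv-u_i\quad(i\notin S).$$
The number of sign changes is odd, so $u_1\equiv-u_1$. Hence $u_i\equiv u_1\equiv -u_1$ for all $i$. By (2), $g$ is integral, and so is $\lambda$. ∎

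**Lemma 3.** *There is a face $F_0$ of $\Gamma$ with ten vertices, involving all six colours, whose monomial is nonzero in $A^{10}(\Gamma)$.*

*Proof.* **Sixteen points.** For each even $S$, consider the equations
$$u_{i+1}=u_i+1\quad(i\in S),\qquad u_{i+1}=-u_i\quad(i\notin S).$$
Going around the cycle gives $u_1=-u_1+\text{const}$, so there is a unique solution $u\in\mathbb R^5$. Let $f_S$ be the vector (2) for this $u$ and $w=1$. It is supported on $T_S\cup Z$, so every product $x_iy_i$ vanishes at $f_S$. By (3), $\sum u_i=0$. Hence $f_S\in D$.

Every coordinate in $T_S$ is nonzero at $f_S$. Otherwise both types of equation would hold at some index, and we could go around the cycle using an even number of sign changes and an odd number of shifts. That would express $0$ as a sum of an odd number of terms $\pm1$.

**A relation on cubics.** The polynomial ring $\mathbb R[D]$ has five variables. The five forms $x_1y_1,\dots,x_4y_4,w$ have no common complex zero other than $0$. Indeed, at such a zero $x_5y_5=0$ by (3), so $u_i=\pm u_1$ for all $i$, and then $\sum u_i=0$ forces $u=0$.

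These forms are therefore a regular sequence. So $\mathbb R[D]/(x_1y_1,\dots,x_4y_4)$ has Hilbert series
$$\frac{(1-q^2)^4}{(1-q)^5}=1+5q+11q^2+15q^3+\cdots.$$
Evaluation at the 16 points $f_S$ gives 16 functionals on its 15-dimensional cubic part. Hence there are real numbers $\lambda_S$, not all zero, such that
$$\sum_S\lambda_S\,G(f_S)=0\quad\text{for every cubic form }G.\tag{4}$$

**The class.** For forms $G\in\mathbb R[D]$ of degree 10, put $\omega(G)=\sum_S\lambda_SG(f_S)$. Let $G$ be a monomial of degree 10 whose support is not a face. There are two possibilities.

- Its $x$- and $y$-variables lie in no single $T_S$. Then $G$ vanishes at every $f_S$.
- It is divisible by $z_0\cdots z_6=-w^7$. Then $G$ is $w^7$ times a cubic, and $\omega(G)=0$ by (4).

Thus $\omega$ descends to $A^{10}(\Gamma)$.

Choose $S$ with $\lambda_S\ne0$ and put $F_0=T_S\cup\{z_1,\dots,z_5\}$. Its monomial is nonzero at $f_S$ and vanishes at the other 15 points, so $\omega$ does not vanish on it. The vertices $z_1,z_3,z_5$ supply all six colours. ∎

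## 4. Proof of Theorem A

### Gluing copies of $\Gamma$

Choose an integer $L\ge2$ with $L\mathbb Z^{12}\subset\Lambda$. For $n\in\mathbb Z$, define a shear of $\mathbb R^2$ by
$$M_n(a,b)=\big(a+nL(a+b),\ b-nL(a+b)\big).$$
Its inverse is $M_{-n}$. A nonzero point $(a',b')\in M_n(\mathbb R^2_{\ge0})$ satisfies
$$\frac{a'}{a'+b'}\in[nL,nL+1].$$
So the sectors $M_n(\mathbb R^2_{\ge0})$ meet pairwise only at the origin.

For $\alpha=(\alpha_0,\dots,\alpha_5)\in\{1,\dots,N\}^6$, let $M_\alpha$ act on $(\mathbb R^2)^6$ by $M_{\alpha_j}$ in block $j$. Both $M_\alpha$ and its inverse are integer matrices congruent to the identity modulo $L$. Hence $M_\alpha$ is an automorphism of $\Lambda$. Put
$$\Delta_N=\bigcup_\alpha M_\alpha\Gamma .$$

**Lemma 4.** *The collection $\Delta_N$ is a smooth fan, and*
$$\dim A^2(\Delta_N)\le153N^5,\qquad \dim A^{10}(\Delta_N)\ge N^6 .$$

*Proof.* Let $\sigma,\tau$ be cones of $\Gamma$, and let $\alpha,\alpha'$ be two indices. Let $H$ be the coordinate subspace on which all blocks $j$ with $\alpha_j\ne\alpha'_j$ vanish.

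Suppose that $M_\alpha p=M_{\alpha'}p'$ with $p\in\sigma$ and $p'\in\tau$. If $\alpha_j=\alpha'_j$, the $j$-th blocks of $p$ and $p'$ agree. Otherwise both blocks vanish, because distinct sectors meet only at the origin. So $p=p'\in H$. Since $M_\alpha$ and $M_{\alpha'}$ agree on $H$,
$$M_\alpha\sigma\cap M_{\alpha'}\tau=M_\alpha(\sigma\cap\tau\cap H)=M_{\alpha'}(\sigma\cap\tau\cap H).\tag{5}$$
The fan $\Gamma$ lies in the nonnegative orthant, so $\sigma\cap\tau\cap H$ is a face of both $\sigma$ and $\tau$. Thus $\Delta_N$ is a fan. It is smooth by Lemma 2.

The space $A^2(\Delta_N)$ is spanned by the monomials attached to pairs $M_\alpha p_v,\ M_\alpha p_{v'}$, where $v=v'$ is allowed. There are $\binom{18}{2}=153$ unordered choices of $v,v'$. For each choice, (1) shows that the pair depends on at most five coordinates of $\alpha$. This proves the first inequality.

Let $\sigma_0$ be the cone on the face $F_0$ of Lemma 3, and let $\mu_\alpha\in A^{10}(\Delta_N)$ be the monomial of $M_\alpha\sigma_0$. Its restriction to $A(M_\alpha\Gamma)\cong A(\Gamma)$ is nonzero.

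If $\alpha'\ne\alpha$, then $\sigma_0\not\subset H$, because $F_0$ involves every colour. By (5), $M_\alpha\sigma_0$ is not a cone of $M_{\alpha'}\Gamma$. So $\mu_\alpha$ restricts to zero in $A(M_{\alpha'}\Gamma)$. The $N^6$ classes $\mu_\alpha$ are therefore linearly independent. ∎

### Part 1

By (F3), choose a smooth complete fan $\Sigma\supset\Delta_N$. Let $\gamma\in A^8(\Sigma)$. By (F1), the cokernel of $\gamma:A^2(\Sigma)\to A^{10}(\Sigma)$ surjects onto
$$A^{10}(\Delta_N)/\gamma A^2(\Delta_N).$$
So it has dimension at least $N^6-153N^5$. By Poincaré duality, $A^2(\Sigma)$ and $A^{10}(\Sigma)$ have the same dimension, so the kernel satisfies the same bound. The bound is positive for $N\ge154$ and tends to infinity with $N$. ∎

### Part 2

Call a pair $(k,m)$ with $k<m$ *bad* if there is a smooth complete toric variety of dimension $k+m$ on which $\kappa^{m-k}:A^k\to A^m$ has a kernel for every $\kappa\in A^1$.

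Let $X$ be as in Part 1 with $r\ge1$. Consider a class $\kappa=\ell+c\eta$ on $X\times\mathbb P^e$, where $\eta$ is the hyperplane class. Choose $0\ne a\in A^2(X)$ with $\ell^8a=0$, and let $s\le8$ be minimal with $\ell^sa=0$. The classes
$$\ell^i\eta^ja\qquad(0\le i<s,\ 0\le j\le e)$$
form a basis of a $\kappa$-stable graded subspace $U$.

First, $\kappa^{8+e}a=0$. So $(2,10+e)$ is bad for all $e\ge0$.

Second, for $0\le e\le7$,
$$\dim U^{2+e}=\min(s,e+1)>\max(0,e+s-8)=\dim U^{10}.$$
So $(2+e,10)$ is bad for $0\le e\le7$.

Finally, if $(k,m)$ is bad, then so is $(k+1,m+1)$. To see this, take the product with $\mathbb P^1\times\mathbb P^1$. Every class in $A^1(\mathbb P^1\times\mathbb P^1)$ annihilates some nonzero class $b$ of the same degree. Multiplying a kernel element by $b$ gives a kernel element on the product.

These three statements cover all pairs with $2\le k<m$ and $m\ge10$. ∎

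## 5. Proof of Theorem B

### The fan

In $\mathbb Z^2$, put $r=(3,1)$ and $s=(-1,3)$, and let
$$B=\{(0,0),(1,0),(0,1),(1,1)\},\qquad C=\{0,\ r,\ s,\ r+s\}.$$
Give the points of each set the signs $+,-,-,+$ in the order listed. These signs are affine dependencies. For a large integer $L$ and $1\le i,j\le4$, put
$$B_i=B+iL(1,0),\qquad C_j=C+jL(3,1).$$
Below, $b,b'$ denote points of $\bigcup B_i$, and $c,c'$ denote points of $\bigcup C_j$. Put $\xi_0=(1,3)$.

Differences within one $B_i$ have directions $(1,0),(0,1),(1,\pm1)$. Differences within one $C_j$ have directions $(3,1),(-1,3),(1,2),(2,-1)$. As $L\to\infty$, the directions between different $B_i$ tend to $(1,0)$, and those between different $C_j$ tend to $(3,1)$. We may therefore fix $L$ so that the following hold.

* **(a)** If $b\ne b'$ and $c\ne c'$, then $b-b'$, $c-c'$ and $\xi_0$ are pairwise nonparallel.
* **(b)** Fix $i\ne i'$ and $c\ne c'$. The signs of the three pairwise determinants of these vectors do not depend on $b\in B_i$ and $b'\in B_{i'}$. The same holds with the roles of $B$ and $C$ exchanged.

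Put $p_b=(1,0,b)$ and $p_c=(0,1,c)$ in $\mathbb Z^4$. Let $\Delta$ consist of the cones
$$\operatorname{cone}(p_b,p_c),\qquad b\in B_i,\ c\in C_j,\ i\ne j,$$
and their faces. An equality $\lambda p_b+\mu p_c=\lambda'p_{b'}+\mu'p_{c'}$ gives $\lambda=\lambda'$, $\mu=\mu'$ and $\lambda(b-b')+\mu(c-c')=0$. By (a), both summands vanish. So $\Delta$ is a fan. The first two coordinates show that it is smooth.

Extend $\Delta$ to a smooth complete fan by (F3). Then star-subdivide each cone not in $\Delta$ at the sum of its generators, in order of decreasing dimension. This is the barycentric subdivision relative to $\Delta$. Each cone of the result is spanned by a cone $\tau\in\Delta$ and the barycentres of a chain of old cones that contain $\tau$ and are not in $\Delta$. We obtain a smooth complete fan $\Sigma\supset\Delta$ with the following property.

* **(c)** Two rays of $\Delta$ are adjacent in $\Sigma$ only if they are adjacent in $\Delta$. Every other ray of $\Sigma$ is adjacent to at most four rays of $\Delta$.

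We will show that $X_\Sigma\times\mathbb P^{d-4}$ satisfies Theorem B.

### Twelve classes with zero products

Let $f_i,g_j\in D(\Sigma)$ be the dependencies given by the signs on $B_i$ and $C_j$. For $i\ne j$, define $\rho_{ij}\in A^2(\Sigma)$ by
$$\int\rho_{ij}\,aa'=a(f_i)\,a'(g_j)+a(g_j)\,a'(f_i)\qquad(a,a'\in A^1(\Sigma)).\tag{6}$$
The right side vanishes on $t_vt_{v'}$ whenever $v\neq v'$ are not adjacent. So it defines a functional on $A^2(\Sigma)$, and hence a class by Poincaré duality.

The class $\rho_{ij}$ takes the value $f_i(b)g_j(c)$ on $\operatorname{cone}(p_b,p_c)$, and vanishes on cones outside $\Delta$. The twelve classes $\rho_{ij}$ have disjoint nonempty supports, so they are linearly independent.

**Lemma 5.** *All products $\rho_{ij}\rho_{i'j'}$ vanish.*

*Proof.* Apply (F4) with $\xi$ generic and close to $(0,0,\xi_0)$. Pairs of cones that share a ray do not contribute. For the other pairs, write
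$$\xi_0=\lambda(b-b')+\mu(c-c').$$
By (a), $\lambda$ and $\mu$ are nonzero. Since $(0,0,\xi_0)=\lambda p_b+\mu p_c-\lambda p_{b'}-\mu p_{c'}$, the pair contributes exactly when $\lambda,\mu>0$. Thus
$$\int\rho_{ij}\rho_{i'j'}=\sum_{\xi_0\in\operatorname{cone}(b-b',\,c-c')}f_i(b)f_{i'}(b')g_j(c)g_{j'}(c')\,|\det(b-b',c-c')|.$$

Suppose that $i\ne i'$, and fix $c\ne c'$. By (b), either all pairs $(b,b')\in B_i\times B_{i'}$ occur in the sum or none does. Also by (b), the absolute determinant agrees on $B_i$ with an affine function of $b$. Since $f_i$ is an affine dependency, the sum vanishes. The case $j\ne j'$ is symmetric.

Now let $(i,j)=(i',j')$. For $b\ne b'$ and $c\ne c'$, exactly one of the four cones $\operatorname{cone}(\pm(b-b'),\pm(c-c'))$ contains $\xi_0$. So the sum equals one quarter of the unrestricted sum.

For $q=(q_1,q_2)$, put $m(q)=\min(|q_1|,|q_2|)$. Then
$$\sum_{b,b'}f_i(b)f_i(b')\,|\det(b-b',q)|=-4|q_1|-4|q_2|+2|q_1+q_2|+2|q_1-q_2|=-4m(q).$$
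Since $r+s=(2,4)$ and $r-s=(4,-2)$, we obtain
$$\int\rho_{ij}^2=4m(r)+4m(s)-2m(r+s)-2m(r-s)=4+4-4-4=0.\qquad∎$$

### The Hodge type is forced

Put $e=d-4$, and let $\Pi$ be the fan of $\mathbb P^e$. Write $A=A(\Sigma\times\Pi)$. Then
$$D:=(A^1)^*=D(\Sigma)\oplus\mathbb R\pi,$$
where $\pi$ equals $1$ on each ray of $\Pi$. If $e=0$, omit $\pi$ throughout.

Suppose that $A$ is isomorphic, with degrees doubled, to the real cohomology ring of a compact Kähler manifold. The circle acts on $A$ by ring automorphisms, with $e^{i\theta}$ acting on $H^{p,q}$ by $e^{i(p-q)\theta}$. It acts trivially on $A^d$. Let $\delta$ denote the infinitesimal generator of this action and of its duals. It is semisimple with purely imaginary eigenvalues.

**Lemma 6.** *Each $\rho_{ij}$, regarded as an element of $A^2$, has Hodge type $(2,2)$.*

*Proof.* The subspace $(A^2)^*\subset\operatorname{Sym}^2D$ is preserved by $\delta$. It consists of the symmetric tensors whose $(v,v')$ entry vanishes for all distinct nonadjacent rays $v,v'$. Write $f\cdot g=f\otimes g+g\otimes f$.

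Let $f$ be one of the $f_i$, or $\pi$. Call an index $j$ *admissible* if $f\ne f_j$. There are at least three admissible indices. For each of them $f\cdot g_j\in(A^2)^*$, and therefore
$$\delta f\cdot g_j+f\cdot\delta g_j\in(A^2)^*.$$

Suppose that $v\notin\operatorname{supp}f$ and $(\delta f)(v)\ne0$. Let $j$ be admissible with $v\notin C_j$. For $c\in C_j$, the $(v,c)$ entry of the tensor above is $(\delta f)(v)\,g_j(c)\ne0$. So $v$ is adjacent to every ray in $C_j$.

This holds for at least two indices $j$, so $v$ is adjacent to at least eight rays of $\Delta$. By (c), $v$ is a ray of $\Pi$ or lies in some $B_k$. In the second case $k$ is admissible, because $v\notin\operatorname{supp}f$. Then $v\in B_k$ would be adjacent to the rays in $C_k$, contradicting (c). So $v$ is a ray of $\Pi$.

It follows that $\delta\pi\in\mathbb R\pi$ and $\delta f_i\in\mathbb Rf_i+\mathbb R\pi$. On these invariant subspaces, $\delta$ is real triangular and semisimple with imaginary eigenvalues. So it vanishes on them, which gives $\delta\pi=\delta f_i=0$. The symmetric argument gives $\delta g_j=0$.

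By (6), every $a\in A^1$ satisfies
$$\int\rho_{ij}\,a^{d-2}=(d-2)(d-3)\,a(f_i)\,a(g_j)\,a(\pi)^e .$$
The right side is invariant under the circle, and the powers $a^{d-2}$ span $A^{d-2}$. By Poincaré duality, $\rho_{ij}$ is invariant. This means that it has type $(2,2)$. ∎

### The contradiction

Write the Kähler class as $\kappa=\ell+c\eta$, where $\ell\in A^1(\Sigma)$ and $\eta$ is the hyperplane class of $\mathbb P^e$.

By (6), the class $\ell\rho_{ij}\in A^3(\Sigma)$ is Poincaré dual to $\ell(f_i)g_j+\ell(g_j)f_i$. These twelve vectors lie in the eight-dimensional span of the $f_i$ and $g_j$. So some nonzero real combination $\rho$ of the $\rho_{ij}$ satisfies $\ell\rho=0$. Then
$$\kappa^{d-3}\rho=c^{e+1}\eta^{e+1}\rho=0 .$$
By Lemma 6, $\rho$ is a nonzero primitive real class of type $(2,2)$. The Hodge–Riemann relations give $\kappa^{d-4}\rho^2\ne0$. But $\rho^2=0$ by Lemma 5. This proves Theorem B. ∎

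## 6. A positive complement

The following argument combines the Hodge–Riemann relations with a perturbation argument in the spirit of [A1]. For dimension three, compare [A2].

**Proposition 7.** *Let $X$ be a smooth complete toric variety of dimension $d$ whose invariant prime divisors $X_v$ are all projective. Then a general class in $H^2(X)$ is a Lefschetz class. In particular, this holds whenever $d\le3$.*

*Proof.* Fix $k<d/2$, and suppose that $\ell^{d-2k}:A^k\to A^{d-k}$ is singular for every $\ell$. Solving over the field of rational functions in $\ell$ and clearing denominators gives a nonzero polynomial map $a:A^1\to A^k$ with $\ell^{d-2k}a(\ell)=0$.

Differentiate the identity $\int\ell^{d-2k}a(\ell)^2=0$ in the direction $t_v$. The term containing the derivative of $a$ vanishes, leaving
$$\int_{X_v}\ell^{d-1-2k}a(\ell)^2=0 .$$

The restriction $A^1(X)\to A^1(X_v)$ is surjective. So $\ell|_{X_v}$ is Kähler for all $\ell$ in some nonempty open set, which may depend on $v$. For such $\ell$, the class $a(\ell)|_{X_v}$ is primitive of type $(k,k)$, and the Hodge–Riemann relations force it to vanish. Being polynomial in $\ell$, it vanishes identically.

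Thus $t_va(\ell)=0$ for all $v$ and all $\ell$. Poincaré duality gives $a=0$, a contradiction. The last assertion follows because complete toric curves and surfaces are projective. ∎

The smallest dimension of a smooth complete toric variety without a Lefschetz class therefore lies between 4 and 12. We do not determine it. We also leave open whether Theorem A(2) has an analogue for $k=1$, and whether Theorem B holds for $d=3$.
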